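\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\pc}{p_{\mathrm{c}}}
\newcommand{\gc}{g^{\mathrm{c}}}
\newcommand{\clu}{\mathcal{C}}
\newcommand{\nb}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\weight}{\mathrm{w}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[Analyticity up to Criticality on Hyperbolic Graphs]{Analyticity of the Percolation Probability up to Criticality on Hyperbolic Graphs}
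\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for Bernoulli bond percolation on any nonamenable, Gromov hyperbolic, quasi-transitive graph, the restriction of the percolation probability to \([\pc,1]\) extends analytically to a neighbourhood of \(\pc\). More precisely, the external field is an analytic function of \(p\) and of the magnetization at the critical point, as postulated by Landau theory. This determines the singularity of the number of clusters per vertex, and shows that the decay rate of the volume of finite clusters is analytic across \(\pc\). The proof cuts clusters along their shadows on spheres, which yields a finite system of equations for the generating function of the volume. A coarse graining argument shows that this system converges in a complex neighbourhood of the critical point.
\end{abstract}

\maketitle

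\section{Introduction}

\subsection{Percolation and the Equation of State}

Throughout, \(G=(V,E)\) is an infinite, connected, locally finite, simple graph which is quasi-transitive, nonamenable and Gromov hyperbolic. Examples are all Cayley graphs of non-elementary hyperbolic groups, and the regular tilings of hyperbolic space by compact polytopes. Under \(\p_p\), edges are open independently with probability \(p\). Fix \(o\in V\). Let \(\clu_x\) be the open cluster of \(x\), seen as a subgraph of \(G\), let \(|\clu_x|\) be its number of vertices, and put \(\clu=\clu_o\). The \emph{magnetization} in the field \(h\geq 0\) is
\begin{equation*}
M(p,h)=1-\e_p\big[e^{-h|\clu|};\,|\clu|<\infty\big].
\end{equation*}
It determines the percolation probability \(\theta(p)=M(p,0)\), the susceptibility \(\chi(p)=\e_p|\clu|\), and
\begin{equation*}
\kappa(p)=\e_p\big[|\clu|^{-1}\big],\qquad \zeta(p)=-\limsup_{n\to\infty}\frac1n\log\p_p(|\clu|=n),
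\end{equation*}
the number of clusters per vertex and the decay rate of the volume. The critical point is \(\pc=\sup\{p:\theta(p)=0\}\), which lies in \((0,1)\).

\subsection{The Problem of the Singularity at \(\pc\)}

Landau theory explains a phase transition by the bifurcation of an equation which is itself regular. For percolation, the postulate reads as follows.

\begin{definition}
\label{def:Landau}
The transition is \emph{of Landau type} if there is a function \(\varphi\), holomorphic near \((\pc,0)\in\mathbb{C}^2\), of the form
\begin{equation*}
\varphi(p,m)=a\,m-b\,(p-\pc)+O\big(|m|^2+|p-\pc|^2\big),\qquad a,b>0,
\end{equation*}
such that, for all real \(p\) close to \(\pc\) and all small \(h\geq0\),
\begin{equation}
\label{eq:EoS}
h=M(p,h)\,\varphi\big(p,M(p,h)\big).
\end{equation}
\end{definition}

This is much stronger than mean-field critical exponents: it makes \(\theta\) the sum of a convergent power series in \(p-\pc\). Analyticity is well understood away from \(\pc\).
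\begin{itemize}
\item Kesten~\cite{Kesten} showed how an exponential tail for \(|\clu|\) gives analyticity, and applied this to \(\chi\) and \(\kappa\) in the subcritical phase.
\item \(\theta\) is analytic on \((\pc,1)\) for \(\Z^d\) \cite{GP} and for nonamenable transitive graphs \cite{HH}.
\end{itemize}
The complex neighbourhoods produced by these arguments shrink as \(p\to\pc\), because the tail of \(|\clu|\) is polynomial at \(\pc\). At the critical point, the following is known.
\begin{itemize}
\item On a regular tree, \eqref{eq:EoS} is an explicit computation (see \cite[Chapter 10]{Grimmett}). Graphs with a tree-like structure, such as Cayley graphs of virtually free groups, can be studied through multi-type branching processes \cite{Spakulova}. This uses finite cut-sets, and so does not apply to one-ended graphs.
\item Mean-field exponents hold on \(\Z^d\) for large \(d\) \cite{HS}. They were obtained for planar nonamenable graphs in \cite{Schonmann}, for some hyperbolic lattices in \cite{MW}, and for all the graphs considered here by Hutchcroft \cite{Hut19}. The operator bound on which \cite{Hut19} rests has recently been announced for all nonamenable quasi-transitive graphs \cite{OpenAI}.
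\item Under that operator bound, \cite{Hut22} gives the tail of finite clusters on both sides of \(\pc\) up to constants, and in particular \(\zeta(p)\asymp(p-\pc)^2\).
\item On nonamenable transitive graphs, \(\kappa\) is twice continuously differentiable at \(\pc\) \cite[Section 1.4]{Hut23}. The nature of its singularity is recorded there as an open problem.
\end{itemize}
Apart from the tree-like case, these results describe leading orders only. We determine the full singularity for all nonamenable, hyperbolic, quasi-transitive graphs, with no planarity or perturbative assumption.

\subsection{Notations and Known Estimates}

Let \(d\) be the graph distance and \(D\) the maximal degree. \(\nb_r(U)\) is the set of vertices within distance \(r\) of \(U\), so that \(|\nb_r(v)|\leq D^{r+1}\). A set is \emph{\(r\)-connected} if any two of its points are joined by a sequence of its points with steps of length at most \(r\). The \emph{level} of \(v\) is \(|v|=d(o,v)\), and \(x\preceq u\) means that \(x\) lies on a geodesic from \(o\) to \(u\). Put
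\begin{equation*}
(x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big),\qquad (x|y)=(x|y)_o .
\end{equation*}
Note that \((x|w)+(x|o)_w=|w|\). Hyperbolicity means that, for some integer \(\delta\geq1\) and all \(x,y,z,w\),
\begin{equation}
\label{eq:hyp}
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta .
\end{equation}
Iterating this inequality gives
\begin{equation}
\label{eq:chain}
(x_0|x_k)\geq\min_{0\leq i<k}(x_i|x_{i+1})-\delta\lceil\log_2k\rceil .
\end{equation}
In particular, if \(x\preceq u\), \(y\preceq v\) and \(|x|=|y|=n\), then
\begin{equation}
\label{eq:fellow}
d(x,y)\leq4\delta+2\max\{0,\,n-(u|v)\}.
\end{equation}
We set \(\Delta=4\delta+2\) and \(\Lambda=D^{\Delta+1}\). The letters \(c,C\) denote positive constants which may change from line to line.

Besides the BK inequality \cite{Grimmett} and the tree-graph inequality \cite{AN}, our only probabilistic input is the following result of Hutchcroft (\cite{Hut19}, Theorem 2.1 and Corollary 1.5 in the arXiv version).

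\begin{theorem}
\label{thm:input}
The matrix \(T(x,y)=\p_{\pc}(y\in\clu_x)\) is a bounded operator on \(\ell^q(V)\) for every \(1<q<\infty\). Moreover, \(\p_{\pc}(|\clu|\geq n)\asymp n^{-1/2}\) as \(n\to\infty\), and \(\chi(p)\asymp(\pc-p)^{-1}\) as \(p\uparrow\pc\).
\end{theorem}

It follows that \(\theta(\pc)=0\) and that
\begin{equation}
\label{eq:sqrt}
\e_{\pc}\big[1-s^{|\clu|}\big]\asymp\sqrt{1-s}\qquad\text{as }s\uparrow1 .
\end{equation}

\subsection{Results}

\begin{theorem}
\label{thm:main}
On every nonamenable, Gromov hyperbolic, quasi-transitive graph, the transition of Bernoulli bond percolation is of Landau type.
\end{theorem}

In the corollaries, \(a,b,\varphi\) are as in Definition~\ref{def:Landau}, and \(\Phi(p,m)=m\varphi(p,m)\).

\begin{corollary}
\label{cor:theta}
The restriction of \(\theta\) to \([\pc,1]\) extends analytically to a neighbourhood of \(\pc\), with derivative \(b/a\) at \(\pc\).
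\end{corollary}
\begin{proof}
For \(p>\pc\) one has \(\theta(p)>0\), so \eqref{eq:EoS} gives \(\varphi(p,\theta(p))=0\). Since \(\theta\) is right-continuous and \(\theta(\pc)=0\), the analytic implicit function theorem applies.
\end{proof}

\begin{corollary}
The restrictions of \(\kappa\) to \([0,\pc]\) and to \([\pc,1]\) extend to functions \(\kappa_-\) and \(\kappa_+\) which are analytic near \(\pc\), and
\begin{equation*}
\kappa_+(p)-\kappa_-(p)=\frac{b^3}{6a^2}(p-\pc)^3+O\big(|p-\pc|^4\big).
\end{equation*}
\end{corollary}
\begin{proof}
We have \(\kappa(p)=\int_0^\infty(1-M(p,h))\,dh\). Fix a small \(h_0>0\). If \(A\) has \(n\) vertices, then \(\p_p(\clu=A)\) is a product of at most \(Dn\) factors \(p\) or \(1-p\). For complex \(p\) near \(\pc\), its modulus is thus at most \(e^{h_0n/2}\,\p_{\pc}(\clu=A)\). Hence \(m_0(p)=M(p,h_0)\) and \(\int_{h_0}^\infty(1-M)\,dh\) are analytic near \(\pc\). The substitution \(h=\Phi(p,m)\) gives
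\begin{equation*}
\int_0^{h_0}M(p,h)\,dh=h_0m_0(p)-\int_0^{m_0(p)}\Phi(p,m)\,dm+\int_0^{\theta(p)}\Phi(p,m)\,dm .
\end{equation*}
So \(\kappa(p)+\int_0^{\theta(p)}\Phi(p,m)\,dm\) is analytic near \(\pc\), and Corollary~\ref{cor:theta} concludes.
\end{proof}

\begin{theorem}
\label{thm:zeta}
The function \(\zeta\) is analytic in a two-sided neighbourhood of \(\pc\), and \(\zeta(p)=\frac{b^2}{4a}(p-\pc)^2+O(|p-\pc|^3)\).
\end{theorem}

\begin{remark}
Hyperbolicity is used directly in Sections~\ref{sec:branches}, \ref{sec:core} and \ref{sec:conclusion}, and not only through Theorem~\ref{thm:input}. We prove nothing about other nonamenable graphs, or about \(\Z^d\).
\end{remark}

\subsection{Organization of the Paper}

In Section~\ref{sec:branches} we decompose a cluster into a core and sub-clusters whose weights factorize exactly, and we deduce a finite system of equations. Section~\ref{sec:core} contains the main estimate: at \(\pc\), the volume of the core has an exponential tail. The system is solved in Section~\ref{sec:classes}, in terms of finitely many square roots. In Section~\ref{sec:conclusion} we show that these square roots coincide and prove Theorems~\ref{thm:main} and~\ref{thm:zeta}. Two elementary tools are proved in Appendix~\ref{app:tools}.

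\section{Branches and Associated Generating Functions}
\label{sec:branches}

For \(|v|\geq n\), the \emph{shadow} of \(v\) at level \(n\) is
\begin{equation*}
\sh_n(v)=\{x:\ |x|=n,\ x\preceq u\text{ for some }u\in\nb_1(v)\}.
\end{equation*}
It is non-empty, and has diameter at most \(\Delta\) by \eqref{eq:fellow}. Two adjacent vertices of level at least \(n\) have intersecting shadows. For a set \(X\) of vertices of level \(m\geq n\), let \(\pr_n(X)\) be the set of \(x\) of level \(n\) such that \(x\preceq y\) for some \(y\in X\). Then
\begin{equation}
\label{eq:heredity}
\sh_n(v)=\pr_n(\sh_m(v))\qquad\text{whenever }n\leq m\leq|v| .
\end{equation}
Indeed, a geodesic from \(o\) to \(u\in\nb_1(v)\) either meets level \(m\), or can be extended by one step to \(v\), which then has level \(m\).

\begin{definition}
A \emph{branch of level \(n\)} is a finite non-empty subgraph \(L\) of \(G\), not necessarily connected, such that
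\begin{enumerate}[label=(B\arabic*)]
\item \label{B1} all vertices of \(L\) have level at least \(n\), and each connected component of \(L\) contains a vertex of level \(n\);
\item \label{B2} \(V(L)\) is a single class for the equivalence relation on \(V(L)\) generated by \(\sh_n(u)\cap\sh_n(v)\neq\varnothing\).
\end{enumerate}
Its \emph{base} is its set of vertices of level \(n\), and its \emph{shadow} is \(X(L)=\bigcup_{v\in V(L)}\sh_n(v)\). Its \emph{state} is the triple \((n,X(L),\Pi)\), where \(\Pi\) is the partition of the base induced by the components of \(L\).
\end{definition}

The shadow is \(\Delta\)-connected and contains the base. The branches of level \(0\) are the finite connected subgraphs containing \(o\). We call them \emph{animals}; they all have the same state.

Let \(L\) be a branch of level \(n\) and let \(m\geq n\). Split the vertices of \(L\) of level at least \(m\) into classes for the relation generated by \(\sh_m(u)\cap\sh_m(v)\neq\varnothing\). Each class, with the edges of \(L\) inside it, is a branch of level \(m\), called a \emph{descendant} of \(L\). Distinct descendants of the same level have disjoint shadows and are not adjacent in \(G\). By \eqref{eq:heredity}, two descendants are nested or disjoint, and descendants of descendants are descendants. By \ref{B1}, a descendant of level \(m>n\) is joined by an edge of \(L\) to a vertex of level \(m-1\).

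Let \(\bar E(L)\) be the set of edges of \(G\) with at least one endpoint in \(V(L)\) and both endpoints of level at least \(n\). For a state \(\xi\), put
\begin{equation*}
\weight_p(L)=p^{|E(L)|}(1-p)^{|\bar E(L)\setminus E(L)|},\qquad g_\xi(p,s)=\sum_{L\text{ of state }\xi}\weight_p(L)\,s^{|V(L)|}.
\end{equation*}
For an animal \(A\), one has \(\weight_p(A)=\p_p(\clu=A)\).

\begin{lemma}
\label{lem:substitution}
Let \(B\) be a descendant of a branch \(L\), and let \(B'\) be a branch with the same state as \(B\). Let \(L'\) be obtained from \(L\) by replacing the vertices and edges of \(B\) by those of \(B'\). Then \(L'\) is a branch with the same state as \(L\), and
\begin{equation*}
\weight_p(L')/\weight_p(B')=\weight_p(L)/\weight_p(B).
\end{equation*}
The descendants of \(L'\) are those of \(B'\), those of \(L\) which are disjoint from \(B\), and those of \(L\) which contain \(B\), with the same replacement made. The latter keep their states.
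\end{lemma}
\begin{proof}
Let \(m\) be the level of \(B\) and \(X=X(B)\). The vertices of \(B'\) have their \(m\)-shadows inside \(X\), while the vertices of \(V(L)\setminus V(B)\) of level at least \(m\) have theirs outside \(X\). So these two sets of vertices are disjoint and non-adjacent. An edge of \(E(L)\setminus E(B)\) which touches \(B\) joins its base, which is also the base of \(B'\), to level \(m-1\). Thus \(L'\) is a subgraph of \(G\), and its descendants of level at least \(m\) are as described.

For \(k\leq m\), \eqref{eq:heredity} shows that each of \(V(B)\) and \(V(B')\) is linked by intersecting \(k\)-shadows, and that the union of these shadows is \(\pr_k(X)\) in both cases. Hence the classes of level \(k\) correspond, and have the same shadows. A path enters and leaves \(B\) or \(B'\) only through the base, on which they induce the same partition. This gives \ref{B1} and the equality of the partitions.

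Finally, \(\bar E(L)\setminus\bar E(B)\) consists of the edges of \(\bar E(L)\) which touch \(V(L)\setminus V(B)\) or join the base of \(B\) to level \(m-1\). It is therefore equal to \(\bar E(L')\setminus\bar E(B')\), which gives the identity for the weights.
\end{proof}

Call a state \emph{realized} if it is the state of a descendant of some animal. For each realized state \(\xi\), fix such an animal and such a descendant. Substituting \(L\) for the descendant defines an injection \(L\mapsto A_\xi[L]\) from the branches of state \(\xi\) onto a set \(\calA_\xi\) of animals. In particular, the descendants of \(L\) have realized states. By Lemma~\ref{lem:substitution},
\begin{equation}
\label{eq:proba}
\p_p(\clu=A_\xi[L])=c_\xi(p)\,\weight_p(L),
\end{equation}
where \(c_\xi(p)\) is a fixed product of factors \(p\) and \(1-p\). So \(0<g_\xi(p,s)<\infty\) for \(0<p<1\) and \(0<s\leq1\). Since \(\theta(\pc)=0\), Scheff\'e's lemma shows that the law of \(\clu\) is continuous at \(\pc\) in total variation. Therefore \(g_\xi\) is continuous at \((\pc,1)\) within \(\{s\leq1\}\). Moreover, \eqref{eq:sqrt} gives
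\begin{equation}
\label{eq:apriori}
0\leq g_\xi(\pc,1)-g_\xi(\pc,s)\leq C_\xi\sqrt{1-s}.
\end{equation}

\subsection*{Types}
Let \(K\) be a large integer, chosen in Section~\ref{sec:core}. A branch or a state is \emph{thin} if its shadow has at most \(K\) vertices, and \emph{thick} otherwise. Put \(\cone(X)=\{u: x\preceq u\text{ for some }x\in X\}\). Two states \((n,X,\Pi)\) and \((n',X',\Pi')\) are \emph{equivalent} if some automorphism \(\gamma\) of \(G\) maps \(X,\Pi,\cone(X)\) to \(X',\Pi',\cone(X')\) and satisfies
\begin{equation}
\label{eq:levels}
|\gamma v|-n'=|v|-n
\end{equation}
for all \(v\in\nb_1(\cone(X))\). A \emph{type} is the equivalence class of a thin realized state. The first part of the next lemma is Cannon's argument for cone types \cite{Cannon}.

\begin{lemma}
\label{lem:types}
There are finitely many types. If \(\gamma\) is an equivalence from \(\xi\) to \(\xi'\), it maps the branches of state \(\xi\) bijectively to those of state \(\xi'\). It preserves weights, and maps descendants to descendants with equivalent states.
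\end{lemma}
\begin{proof}
Write \(f(v)=|v|-n\), \(f'(v)=|\gamma v|-n'\), \(Y=\cone(X)\) and \(Y'=\gamma^{-1}\cone(X')\). A thin shadow has diameter at most \(K\Delta\). By quasi-transitivity, finiteness follows if we show that, when \(\gamma X=X'\) and \(f=f'\) on \(\nb_\Delta(X)\), one has \(Y=Y'\) and \(f=f'\) on \(\nb_1(Y)\).

Let \(v\in\nb_1(Y)\). If \(|v|<n\), then \(v\in\nb_1(X)\). Otherwise, take \(y\preceq v\) of level \(n\). By \eqref{eq:fellow}, \(y\in\nb_\Delta(X)\), so \(f'(v)\leq f'(y)+d(y,v)=f(v)\). Thus \(f'\leq f\) on \(\nb_1(Y)\), and symmetrically \(f\leq f'\) on \(\nb_1(Y')\). Next, \(u\in Y\) implies \(u\in Y'\), by induction on \(f(u)\). This is clear for \(u\in X\). Any other \(u\in Y\) has a neighbour \(u^-\in Y\) with \(f(u^-)=f(u)-1\), and \(u^-\in Y'\) by induction. Then \(f=f'\) at \(u\) and at \(u^-\), so \(\gamma u^-\preceq\gamma u\) and \(u\in Y'\). By symmetry, \(Y=Y'\).

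Now let \(\gamma\) be an equivalence and let \(v\) be a vertex of a branch of state \(\xi\). For \(n\leq m\leq|v|\), the set \(\sh_m(v)\) consists of the endpoints of level \(m\) of the paths which start in \(\nb_1(v)\) and along which \(f\) strictly decreases. These paths stay in \(Y\), because \(\sh_n(v)\subset X\). As \(f=f'\) on \(\nb_1(Y)\), the same paths are obtained with \(f'\) in place of \(f\). So \(\gamma\) preserves shadows, hence branches and descendants, and it preserves the sets \(\bar E\). The cone of the shadow of a descendant is swept out by the paths starting in that shadow along which \(f\) strictly increases. These paths stay in \(Y\), so this cone is preserved as well.
\end{proof}

We fix a realized representative of each type \(\tau\), and write \(g_\tau\) for its generating function, \(g=(g_\tau)_\tau\), and \(\gc=g(\pc,1)\). The state of the animals forms a type \(\mathfrak o\) on its own, since for any other state the right-hand side of \eqref{eq:levels} takes the value \(-1\). Thus
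\begin{equation}
\label{eq:Mg}
M(p,h)=1-g_{\mathfrak o}(p,e^{-h}).
\end{equation}

\subsection*{The System of Equations}
The \emph{exits} of a branch \(L\) are its maximal thin descendants other than \(L\). Its \emph{core}, \(\core(L)\), is the set of its vertices which lie in no exit. Its \emph{piece} \(P\) is the data of the core, of the edges of \(L\) which lie in no exit, and of the states of the exits. Write \(|P|=|\core(L)|\geq1\). Each exit is joined by an edge to the core, so there are at most \(D|P|\) exits.

By Lemma~\ref{lem:substitution}, the branches with a given piece are obtained by choosing freely one branch of the prescribed state for each exit, and the weights factorize. Summing over these choices gives
\begin{equation}
\label{eq:system}
g(p,s)=\Psi\big(p,s,g(p,s)\big),\qquad 0<p<1,\quad 0<s\leq1,
\end{equation}
where
\begin{equation}
\label{eq:Psi}
\Psi_\tau(p,s,y)=\sum_P p^{\alpha(P)}(1-p)^{\beta(P)}s^{|P|}\prod_{\text{exits of }P}y_{\text{type of the exit}} .
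\end{equation}
The sum is over the pieces of the branches whose state is the representative of \(\tau\). The exponents \(\alpha(P),\beta(P)\geq0\) count edges touching the core or the base of an exit, so \(\alpha(P)+\beta(P)\leq(D+KD^2)|P|\).

\section{Coarse Graining of the Core}
\label{sec:core}

This section is devoted to the following estimate. It plays the part of the mass gap in Ornstein--Zernike theory \cite{CCC}.

\begin{lemma}
\label{lem:gap}
\(K\) can be chosen so that, for every thin realized state \(\xi\), there are \(c,C>0\) such that for all \(N\),
\begin{equation*}
\sum_{L\text{ of state }\xi,\ |\core(L)|\geq N}\weight_{\pc}(L)\leq Ce^{-cN}.
\end{equation*}
\end{lemma}

The reason is that \(K\) consecutive points of a shadow fit in a ball of radius of order \(\log K\). A large core is therefore confined to a region which has few possible shapes, and a critical cluster is very unlikely to put many vertices in such a region. Set
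\begin{equation*}
j=\Delta+\delta\lceil\log_2(\Lambda K)\rceil .
\end{equation*}

\begin{lemma}
\label{lem:cover}
Suppose \(K\geq2\Lambda\). Let \(L\) be a branch and \(x_0\in X(L)\). There are a set \(W\) with \(\core(L)\subset W\subset V(L)\), and a \(5j\)-connected set \(Z\ni x_0\), such that
\begin{equation*}
W\subset\nb_{3j}(Z),\qquad |Z|\leq1+12\Lambda Dj\,|W|/K .
\end{equation*}
\end{lemma}
\begin{proof}
Let \(X\) be a \(\Delta\)-connected finite set of vertices of level \(m\). Apply Lemma~\ref{lem:cut} to a spanning tree of \(X\) with steps of length at most \(\Delta\). It splits \(X\) into at most \(1+|X|/K\) sets, which we call \emph{blocks}, each \(\Delta\)-connected and of size at most \(\Lambda K\). By \eqref{eq:chain}, two points \(y,y'\) of a block satisfy \((y|y')\geq m-j\). So a block has diameter at most \(2j\). If \(m\geq j\), its image under \(\pr_{m-j}\) has diameter at most \(4\delta\), by \eqref{eq:fellow}. Hence
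\begin{equation}
\label{eq:contraction}
|\pr_{m-j}(X)|\leq\Lambda\big(1+|X|/K\big).
\end{equation}

Write \(n(B)\) for the level of a branch \(B\). Let \(\calT\) be the smallest family which contains \(L\) and contains, with each \(B\), all thick descendants of \(B\) of level at most \(n(B)+j\). Put
\begin{equation*}
W(B)=\{v\in V(B):|v|<n(B)+j\},\qquad W=\bigcup_{B\in\calT}W(B),
\end{equation*}
and \(S=\sum_{B\in\calT}|X(B)|\). The core is the union of the bases of the descendants which lie in no exit. These belong to \(\calT\), so \(\core(L)\subset W\).

Let \(B\in\calT\) have level \(n\). By \eqref{eq:heredity}, \(X(B)\) is the union of the sets \(\sh_n(v)\) for \(v\in W(B)\), and of the sets \(\pr_n(X(B'))\) for the descendants \(B'\) of \(B\) of level \(n+j\). There are at most \(D|W(B)|\) such \(B'\), since each is adjacent to \(W(B)\). By \eqref{eq:contraction},
\begin{equation*}
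|X(B)|\leq\Lambda(1+2D)|W(B)|+\frac{\Lambda}{K}\sum_{B'\text{ thick}}|X(B')| .
\end{equation*}
Sum this over \(B\in\calT\). A vertex lies in at most \(j\) of the sets \(W(B)\). A thick \(B'\) appears for at most one \(B\), and belongs to \(\calT\). So \(S\leq3\Lambda Dj|W|+S/2\), that is, \(S\leq6\Lambda Dj|W|\).

Let \(Z\) consist of one point from each block of each \(X(B)\), \(B\in\calT\), with \(x_0\) among the chosen points. All members of \(\calT\) other than \(L\) are thick, so \(|Z|\leq1+2S/K\). We have \(W(B)\subset\nb_j(X(B))\subset\nb_{3j}(Z)\). Finally, the shadow of each member of \(\calT\setminus\{L\}\) is within distance \(j\) of the shadow of a member of smaller level. So \(\bigcup_{B\in\calT}X(B)\) is \(j\)-connected, and \(Z\) is \(5j\)-connected.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Take \(K=t^2\) with \(t\) a large integer. There is \(\nu\), depending only on \(G\), such that \(D^{4j}\leq t^{\nu}\) for all \(t\geq2\). Fix an integer \(q>\nu+1\) and a point \(x_0\) of the shadow of \(\xi\). To each branch \(L\) of state \(\xi\), attach sets \(W,Z\) as in Lemma~\ref{lem:cover}. It suffices to bound the total weight of the branches with \(|W|=N\), for \(N\geq4Dt\). By \eqref{eq:proba}, this weight is \(c_\xi(\pc)^{-1}\) times the probability that \(\clu=A_\xi[L]\) for such an \(L\).

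We first count the possible sets \(Z\). Put \(z=1+12\Lambda DjN/t^2\). The set \(Z\) is the range of a walk from \(x_0\) with \(\lfloor 2z\rfloor\) steps of length at most \(5j\). As \(j=O(\log t)\), the number of possibilities is at most
\begin{equation}
\label{eq:entropy}
D^{12jz}\leq D^{12j}\,e^{N/(4Dt)}
\end{equation}
when \(t\) is large. Also \(z\leq N\), so that \(U=\nb_{3j}(Z)\) has at most \(t^\nu N\) vertices.

Now fix \(Z\), and suppose that \(\clu\) is finite and contains \(N\) vertices of \(U\). Apply Lemma~\ref{lem:cut} to a spanning tree of \(\clu\). It yields at least \(N/(Dt)-1\geq k:=\lceil N/(2Dt)\rceil\) disjoint open trees, each containing at least \(t\) vertices of \(U\). So the events \(\{|\clu_{x}\cap U|\geq t\}\) occur disjointly for \(k\) distinct vertices \(x\in U\). By the BK inequality, Markov's inequality and Lemma~\ref{lem:moments}, the probability of this is at most
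\begin{equation*}
\frac1{k!}\Big(\sum_{x\in U}\p_{\pc}\big(|\clu_x\cap U|\geq t\big)\Big)^k\leq\Big(\frac{eC_qt^{\nu-q}N}{k}\Big)^k\leq\big(2eDC_qt^{\nu+1-q}\big)^k .
\end{equation*}
For large \(t\), this is at most \(e^{-k}\leq e^{-N/(2Dt)}\). Multiplying by \eqref{eq:entropy} gives the bound \(D^{12j}e^{-N/(4Dt)}\). All the conditions imposed on \(t\) depend only on \(G\).
\end{proof}

From now on, \(K\) is fixed as in Lemma~\ref{lem:gap}.

\begin{corollary}
\label{cor:holomorphic}
The series \eqref{eq:Psi} converge normally in a complex neighbourhood of \((\pc,1,\gc)\).
\end{corollary}
\begin{proof}
At \((\pc,1,\gc)\), the terms with \(|P|=N\) are positive and sum to at most \(Ce^{-cN}\), by Lemma~\ref{lem:gap}. Each is a product of \(O(N)\) factors \(p\), \(1-p\), \(s\) or \(y_\tau\), none of which vanishes at this point. In a small neighbourhood, the modulus of each term is therefore multiplied by at most \(e^{cN/2}\).
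\end{proof}

\section{Critical Classes of Types}
\label{sec:classes}

Irreducible positive systems have square-root singularities, by the theorem of Drmota, Lalley and Woods (see \cite[Section VII.6]{FS}). The system \eqref{eq:system} is reducible, so we carry out the analysis directly, using \eqref{eq:apriori} to exclude degenerate cases. In what follows, ``near criticality'' means for real \((p,s)\) close to \((\pc,1)\), with \(s\leq1\). There, \(g(p,s)\) is close to \(\gc\).

Let \(J=\partial_y\Psi(\pc,1,\gc)\), a matrix with non-negative entries. Write \(\tau\to\tau'\) if \(J_{\tau\tau'}>0\), that is, if some piece in \(\Psi_\tau\) has an exit of type \(\tau'\). A \emph{class} is a strongly connected component of this directed graph, and \(J_I\) is the diagonal block of the class \(I\).

The spectral radius of \(J_I\) is at most \(1\). Indeed, for \(p=\pc\) and \(s<1\), the vector \(\partial_sg\) is finite and positive, and \eqref{eq:system} gives \(\partial_sg\geq(\partial_y\Psi)\,\partial_sg\). So the spectral radius of \(\partial_y\Psi(\pc,s,g(\pc,s))\) is at most \(1\), and we let \(s\uparrow1\).

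Call \(I\) \emph{critical} if the spectral radius of \(J_I\) equals \(1\). Call a type \emph{regular} if no critical class can be reached from it. The regular types form a closed subsystem of \eqref{eq:system}, whose Jacobian has spectral radius less than \(1\). By the implicit function theorem, their generating functions agree near criticality with holomorphic functions. By \eqref{eq:sqrt}, \(\mathfrak o\) is not regular, so there is at least one critical class.

\begin{lemma}
\label{lem:class}
Let \(I\) be a critical class.
\begin{enumerate}[label=(\roman*)]
\item There are a function \(\rho_I\) holomorphic near \(\pc\), and functions \(F_\tau\), \(\tau\in I\), holomorphic near \((\pc,0)\), with \(\rho_I(\pc)=1\) and \(\partial_zF_\tau(\pc,0)\neq0\), such that near criticality \(\rho_I(p)\geq1\) and
\begin{equation*}
g_\tau(p,s)=F_\tau(p,z),\qquad z=\sqrt{\rho_I(p)-s}.
\end{equation*}
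\item For real \(p\) near \(\pc\) and \(\tau\in I\), the power series \(g_\tau(p,\cdot)\) has radius of convergence \(\rho_I(p)\).
\item For some \(\tau\in I\), some piece in \(\Psi_\tau\) has two exits with types in \(I\).
\end{enumerate}
\end{lemma}
\begin{proof}
By the Perron--Frobenius theorem, \(1\) is an algebraically simple eigenvalue of \(J_I\). Let \(\ell\) and \(r\) be positive left and right eigenvectors, with \(\ell\cdot r=1\).

We first assume that \(I\) is \emph{last}, meaning that every type outside \(I\) which can be reached from \(I\) is regular. Inserting the regular generating functions in \eqref{eq:system} gives \(g_I=\Theta(p,s,g_I)\), where \(\Theta\) is holomorphic and real at real points. Write \(y=\gc_I+xr+u\) with \(\ell\cdot u=0\). The matrix \(J_I-\mathrm{Id}\) is invertible on \(\ker\ell\). So the component of \(\Theta(p,s,y)-y\) in \(\ker\ell\) vanishes exactly when \(u=u(p,s,x)\), for a holomorphic function \(u\) with \(\partial_xu(\pc,1,0)=0\). The remaining equation is
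\begin{equation*}
f(p,s,x):=\ell\cdot\big(\Theta(p,s,y)-y\big)=0,\qquad y=\gc_I+xr+u(p,s,x).
\end{equation*}
At \((\pc,1,0)\), we have
\begin{equation*}
f=\partial_xf=0,\qquad\partial_sf=\ell\cdot\partial_s\Theta>0,\qquad\partial_x^2f=\ell\cdot\partial_y^2\Theta(r,r)\geq0 .
\end{equation*}
The function \(x(p,s)=\ell\cdot(g_I(p,s)-\gc_I)\) solves \(f=0\), and \(x(\pc,s)=O(\sqrt{1-s})\) by \eqref{eq:apriori}. If \(\partial_x^2f\) vanished, Taylor's formula would give \((1-s)\partial_sf=O((1-s)^{3/2})\), which is false. So \(\partial_x^2f>0\), and this is (iii).

Solve \(f=0\) for \(s\), as \(s=S(p,x)\). Then \(\partial_xS=0\) and \(\partial_x^2S<0\) at \((\pc,0)\). Let \(x_*(p)\) be the zero of \(\partial_xS(p,\cdot)\) near \(0\), and put \(\rho_I(p)=S(p,x_*(p))\). Then
\begin{equation*}
\rho_I(p)-S(p,x)=(x_*(p)-x)^2H(p,x),\qquad H(\pc,0)>0 .
\end{equation*}
Hence \(p\) and \(z=(x_*(p)-x)\sqrt{H(p,x)}\) are local coordinates, in which \(S=\rho_I(p)-z^2\). Near criticality \(x(p,s)\) is real, so \(z\) is real, and \(s=1\) gives \(\rho_I(p)\geq1\). For \(s<1\) we have \(\partial_sx>0\), so \(\partial_xS>0\), so \(x<x_*(p)\) and \(z>0\). By continuity in \(s\), \(z=\sqrt{\rho_I(p)-s}\) for \(s=1\) too. Expressing \(y\) in the coordinates \((p,z)\) gives (i), with \(\partial_zF(\pc,0)=-r/\sqrt{H(\pc,0)}\).

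The formula in (i) continues \(g_\tau(p,\cdot)\) analytically along the real axis up to \(\rho_I(p)\), where its derivative blows up. The coefficients of \(g_\tau(p,\cdot)\) are non-negative, so Pringsheim's theorem gives (ii).

It remains to show that every critical class is last. If \(I\) is not, then a last critical class \(I'\neq I\) can be reached from it. Put \(v(s)=\gc-g(\pc,s)\geq0\). By \eqref{eq:system}, \eqref{eq:apriori} and Taylor's formula,
\begin{equation}
\label{eq:linearized}
v(s)=Jv(s)+O(1-s).
\end{equation}
By (i) for \(I'\), we have \(v_{\tau'}(s)\geq c\sqrt{1-s}\) for \(\tau'\in I'\) and \(s\) near \(1\). By \eqref{eq:linearized}, such a bound holds for every type \(\tau'\) from which \(I'\) can be reached. There is such a type \(\tau'\notin I\) with \(\tau\to\tau'\) for some \(\tau\in I\). Pair the \(I\)-component of \eqref{eq:linearized} with \(\ell\). The terms in \(v_I\) cancel, leaving \(\ell_\tau J_{\tau\tau'}v_{\tau'}(s)\leq C(1-s)\), a contradiction.
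\end{proof}

\section{Concluding the Proof of Theorems~\ref{thm:main} and~\ref{thm:zeta}}
\label{sec:conclusion}

\subsection{Equality of the Branch Points}

There may be several critical classes. The same difficulty arises for random walks on hyperbolic groups \cite{Gouezel}, and here too we show that all these classes have the same singularity. We do so by grafting branches of one class onto a branch of another.

\begin{lemma}
\label{lem:equal}
If \(I\) and \(I'\) are critical classes, then \(\rho_I=\rho_{I'}\).
\end{lemma}

Fix \(\tau\in I\), with representative \(\xi=(n,X,\Pi)\), and fix \(\tau'\in I'\). The type \(\mathfrak o\) is never the type of an exit, so it is not in a critical class, and \(n\geq1\). The first step provides room for the graft.

\begin{claim}
\label{claim:ball}
For every \(R\), some branch of state \(\xi\) contains all the vertices of a ball \(\nb_R(v)\).
\end{claim}
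\begin{proof}
Suppose not. Let \(V_0=V(A_\xi[L])\setminus V(L)\), a finite set which does not depend on \(L\). Consider the balls of radius \(R\) which avoid \(V_0\), and call one of them open if all the edges inside it are open. On the event \(\{\clu\in\calA_\xi\}\), the cluster meets no open ball.

Colour \(V\) with finitely many colours, so that balls whose centres have the same colour are disjoint. Fix a colour, and explore \(\clu\) by revealing, one at a time, edges incident to the vertices already discovered. When a ball of this colour is first reached, reveal all the edges inside it. None of them has been revealed before, so the ball is open with conditional probability at least \(c>0\). If \(|\clu|\geq N\), then \(\clu\) contains the centres of at least \(cN-C\) balls of some colour. Hence \(\p_{\pc}(\clu\in\calA_\xi,\,|\clu|\geq N)\) decays exponentially. By \eqref{eq:proba}, the radius of convergence of \(g_\tau(\pc,\cdot)\) exceeds \(1\), which contradicts Lemma~\ref{lem:class}.
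\end{proof}

The second step provides two copies of \(\tau'\) pointing in different directions.

\begin{claim}
\label{claim:two}
There are two states \(\xi_1,\xi_2\) of type \(\tau'\), with the same level \(n'\) and with shadows \(X_1,X_2\), such that \((y_1|y_2)\leq n'\) for all \(y_1\in\cone(X_1)\) and \(y_2\in\cone(X_2)\).
\end{claim}
\begin{proof}
By Lemma~\ref{lem:class}(iii), the irreducibility of \(J_{I'}\), and Lemmas~\ref{lem:substitution} and~\ref{lem:types}, some branch of type \(\tau'\) has two disjoint descendants of type \(\tau'\). Substitute a copy of this branch for each of them, and repeat. After \(k\) rounds we have a branch with at least \(2^k\) disjoint descendants of type \(\tau'\), spread over \(O(k)\) levels. For large \(k\), more than \(K\Lambda\) of them have the same level \(n'\). Their shadows are disjoint and have at most \(K\) vertices each, so two of these shadows are at distance greater than \(4\delta\). Now use \eqref{eq:fellow}.
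\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:equal}]
Let \(c_0\) be an integer such that every vertex is within distance \(c_0\) of the orbit of \(o\). Put \(c_1=3c_0+\delta\) and \(R=c_1+6\delta+1\). Let \(L_0\) be a branch of state \(\xi\) containing \(\nb_R(v)\), as in Claim~\ref{claim:ball}. Then \(|v|\geq n+R\). Put
\begin{equation*}
m=|v|-c_1-2\delta,\qquad\Omega=\{u:(u|v)\geq m\}.
\end{equation*}
Every \(u\in\Omega\) satisfies
\begin{equation}
\label{eq:room}
|u|>n\qquad\text{and}\qquad\sh_n(u)\subset X .
\end{equation}
Indeed, if \(u'\in\nb_1(u)\), then \((u'|v)\geq m-1>n\). By \eqref{eq:fellow}, on any geodesic from \(o\) to \(u'\), the vertex of level \(m-1\) lies in \(\nb_R(v)\subset V(L_0)\). So the vertex of level \(n\) lies in \(X\).

Next, there are vertices \(w\) in the orbit of \(o\), with \(|w|\) arbitrarily large, such that
\begin{equation}
\label{eq:far}
(w|v)\geq|v|-c_1=m+2\delta .
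\end{equation}
To find one, move a long geodesic by an automorphism so that its midpoint is within \(2c_0\) of \(v\). Its endpoints satisfy \((w'|w'')_v\leq2c_0\). By \eqref{eq:hyp}, one of them, say \(w'\), has \((w'|o)_v\leq2c_0+\delta\). Take \(w\) in the orbit of \(o\) within \(c_0\) of \(w'\).

Write \(w=\gamma o\), with \(\gamma\) an automorphism. In the notation of Claim~\ref{claim:two}, \((\gamma y_1|\gamma y_2)_w\leq n'\) for all \(y_1,y_2\). By \eqref{eq:hyp}, there is \(i\in\{1,2\}\) such that \((\gamma y|o)_w\leq n'+\delta\) for all \(y\in\cone(X_i)\). Therefore
\begin{equation*}
(u|w)\geq|w|-n'-\delta\qquad\text{for all }u\in\nb_{n'}(w)\cup\gamma\cone(X_i).
\end{equation*}
We take \(|w|\) so large that the right-hand side exceeds the level of every vertex of \(L_0\). Then these vertices \(u\) are not in \(L_0\), and they lie in \(\Omega\) by \eqref{eq:hyp} and \eqref{eq:far}.

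Follow a geodesic from \(w\) towards \(o\). By \eqref{eq:hyp} and \eqref{eq:far}, it stays in \(\Omega\) down to level \(m+\delta\), where it is in \(\nb_R(v)\) by \eqref{eq:fellow}. Stop it at its first vertex in \(L_0\). Let \(Q\) be the union of this path and of the subgraph of \(G\) induced on \(\nb_{n'}(w)\).

Let \(B\) be any branch of state \(\xi_i\). Each component of \(\gamma B\) meets \(\gamma X_i\subset\nb_{n'}(w)\). So \(Q\cup\gamma B\) is connected, lies in \(\Omega\), and shares exactly one vertex with \(L_0\). By \eqref{eq:room}, \(L=L_0\cup Q\cup\gamma B\) is a branch of state \(\xi\). Since \(L_0\) and \(Q\) are fixed and finite, the map \(B\mapsto L\) has fibres of bounded size, and \(\weight_p(L)\geq c(p)\weight_p(B)\) with \(c(p)>0\). Also \(|V(L)|\geq|V(B)|\). Hence, for \(s\geq1\), the series \(g_{\tau'}(p,s)\) converges whenever \(g_\tau(p,s)\) does. By Lemma~\ref{lem:class}, \(\rho_I(p)\leq\rho_{I'}(p)\) for real \(p\) near \(\pc\). Exchanging \(I\) and \(I'\) gives equality.
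\end{proof}

\subsection{Analyticity of the Equation of State}

Let \(\rho\) be the common value of the \(\rho_I\). In the equations \eqref{eq:system} of the types which lie in no critical class, insert \(s=\rho(p)-z^2\), and insert \(F_\tau(p,z)\) for the critical types. The Jacobian of the resulting system is block triangular, and its diagonal blocks have spectral radius less than \(1\). By the implicit function theorem, there is a function \(F\), holomorphic near \((\pc,0)\), such that near criticality
\begin{equation}
\label{eq:root}
g_{\mathfrak o}(p,s)=F\big(p,\sqrt{\rho(p)-s}\,\big).
\end{equation}
By \eqref{eq:sqrt}, \(F(\pc,0)=1\) and \(\partial_zF(\pc,0)<0\). So the equation \(m=1-F(p,z)\) has a holomorphic solution \(z=z(p,m)\) near \((\pc,0)\). By \eqref{eq:Mg}, we get \(h=\Phi(p,M(p,h))\) for real \(p\) near \(\pc\) and small \(h\geq0\), where
\begin{equation}
\label{eq:Phi}
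\Phi(p,m)=-\log\big(\rho(p)-z(p,m)^2\big).
\end{equation}
For \(p\leq\pc\), taking \(h=0\) gives \(\Phi(p,0)=0\). This identity extends to all \(p\) near \(\pc\), so \(\Phi(p,m)=m\varphi(p,m)\) with \(\varphi\) holomorphic. By \eqref{eq:Phi}, \(\Phi(\pc,m)=am^2+O(|m|^3)\), where \(a=\partial_zF(\pc,0)^{-2}>0\). For \(p<\pc\), letting \(h\downarrow0\) in \eqref{eq:EoS} gives \(\varphi(p,0)=1/\chi(p)\). By Theorem~\ref{thm:input}, \(b=-\partial_p\varphi(\pc,0)\) is positive. This proves Theorem~\ref{thm:main}.

\subsection{Analyticity of the Decay Rate}

The series \(g_{\mathfrak o}(p,s)=\sum_n\p_p(|\clu|=n)s^n\) has radius of convergence \(e^{\zeta(p)}\). By \eqref{eq:root} and Pringsheim's theorem, this radius equals \(\rho(p)\) for real \(p\) near \(\pc\). So \(\zeta=\log\rho\) is analytic there. By \eqref{eq:Phi}, \(-\zeta(p)\) is the minimum of \(\Phi(p,m)\) over small real \(m\). As
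\begin{equation*}
\Phi(p,m)=am^2-b(p-\pc)m+O\big(|m|^3+|p-\pc|^3\big),
\end{equation*}
this minimum is \(-\frac{b^2}{4a}(p-\pc)^2+O(|p-\pc|^3)\). This proves Theorem~\ref{thm:zeta}.

\appendix

\section{Cutting Trees and Counting Visits}
\label{app:tools}

\subsection*{Cutting a Tree}

\begin{lemma}
\label{lem:cut}
Consider a finite tree with degrees at most \(D'\) in which \(N\) vertices are marked, and let \(t\geq1\) be an integer. The vertices can be partitioned into at most \(1+N/t\) subtrees with at most \(D't\) marks each, in such a way that at least \(N/(D't)-1\) of these subtrees have at least \(t\) marks.
\end{lemma}
\begin{proof}
Root the tree. As long as at least \(t\) marks remain, take a vertex farthest from the root among those whose subtree has at least \(t\) marks, and remove that subtree. It has at most \(1+D'(t-1)\leq D't\) marks. What is left at the end is empty, or is a subtree with fewer than \(t\) marks.
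\end{proof}

\subsection*{Visits of a Critical Cluster to a Set}

\begin{lemma}
\label{lem:moments}
For every integer \(q\geq1\) there is \(C_q<\infty\) such that, for every finite \(U\subset V\),
\begin{equation*}
\sum_{x\in U}\e_{\pc}\big[|\clu_x\cap U|^q\big]\leq C_q|U| .
\end{equation*}
\end{lemma}
\begin{proof}
The left-hand side is the sum, over \(x_0,\dots,x_q\in U\), of the probability that these vertices lie in one cluster. The tree-graph inequality \cite{AN} bounds this probability by a sum over the finitely many trees with leaves \(x_0,\dots,x_q\) and internal vertices of degree three. Each edge carries a factor \(T\), and the internal vertices are summed over \(V\).

Fix such a tree and root it at \(x_0\). Consider an edge together with everything below it, and suppose that this part has \(k\) leaves, \(1\leq k\leq q\). Summing over all its vertices except the top one gives a function \(\phi\) on \(V\). If \(k=1\), then \(\phi=T\mathbf 1_U\). Otherwise \(\phi=T(\phi'\phi'')\), where \(\phi',\phi''\) correspond to the two edges immediately below. By induction, H\"older's inequality and Theorem~\ref{thm:input},
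\begin{equation*}
\|\phi\|_{(q+1)/k}\leq C|U|^{k/(q+1)} .
\end{equation*}
For the edge at \(x_0\) we have \(k=q\), and H\"older's inequality gives \(\sum_{x_0\in U}\phi(x_0)\leq C|U|\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} M.~Aizenman and C.~M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.}, 36, 1984.

\bibitem{CCC} M.~Campanino, J.~T. Chayes, and L.~Chayes. Gaussian fluctuations of connectivities in the subcritical regime of percolation. \emph{Probab. Theory Related Fields}, 88, 1991.

\bibitem{Cannon} J.~W. Cannon. The combinatorial structure of cocompact discrete hyperbolic groups. \emph{Geom. Dedicata}, 16, 1984.

\bibitem{FS} P.~Flajolet and R.~Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.

\bibitem{GP} A.~Georgakopoulos and C.~Panagiotis. Analyticity results in Bernoulli percolation. \emph{Mem. Amer. Math. Soc.}, 288, 2023.

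\bibitem{Gouezel} S.~Gou\"ezel. Local limit theorem for symmetric random walks in Gromov-hyperbolic groups. \emph{J. Amer. Math. Soc.}, 27, 2014.

\bibitem{Grimmett} G.~Grimmett. \emph{Percolation}. Springer, second edition, 1999.

\bibitem{HS} T.~Hara and G.~Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.}, 128, 1990.

\bibitem{HH} J.~Hermon and T.~Hutchcroft. Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution. \emph{Invent. Math.}, 224, 2021.

\bibitem{Hut19} T.~Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.}, 29, 2019. arXiv:1804.10191.

\bibitem{Hut22} T.~Hutchcroft. Slightly supercritical percolation on nonamenable graphs I: the distribution of finite clusters. \emph{Proc. Lond. Math. Soc.}, 125, 2022. arXiv:2002.02916.

\bibitem{Hut23} T.~Hutchcroft. Continuity of the Ising phase transition on nonamenable groups. \emph{Comm. Math. Phys.}, 404, 2023. arXiv:2007.15625.

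\bibitem{Kesten} H.~Kesten. Analyticity properties and power law estimates of functions in percolation theory. \emph{J. Stat. Phys.}, 25, 1981.

\bibitem{MW} N.~Madras and C.~C. Wu. Trees, animals, and percolation on hyperbolic lattices. \emph{Electron. J. Probab.}, 15, 2010.

\bibitem{OpenAI} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{Schonmann} R.~H. Schonmann. Mean-field criticality for percolation on planar non-amenable graphs. \emph{Comm. Math. Phys.}, 225, 2002.

\bibitem{Spakulova} I.~\v{S}pakulov\'a. Critical percolation of virtually free groups and other tree-like graphs. \emph{Ann. Probab.}, 37, 2009.

\end{thebibliography}

\end{document}
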